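# Strong well-posedness of monotone gradient systems in Hilbert space with bounded measurable drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong existence and pathwise uniqueness for the Langevin equation of an arbitrary log-concave probability measure on a Hilbert space, driven by cylindrical noise and perturbed by an arbitrary bounded Borel drift. This holds for every starting point in the support of the measure. Solutions converge in probability when the data converge, the measures only weakly. For Gaussian measures, this removes the restriction to almost every initial condition from the infinite-dimensional Veretennikov theorem of Da Prato, Flandoli, Priola and Röckner. For zero drift, it shows that the processes constructed in law by Zambotti and by Ambrosio, Savaré and Zambotti are strong solutions. The main tool is a bound on the derivative of the stochastic flow that is independent of the dimension and of all derivatives of the coefficients.

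## 1. Introduction and results

Let $H$ be a separable Hilbert space and $W$ a cylindrical Wiener process on a filtered probability space satisfying the usual conditions. Fix $T<\infty$. The motivating problem is

$$dX_t\in\big(AX_t-\partial U(X_t)+B(t,X_t)\big)\,dt+dW_t,\qquad X_0=x. \tag{1.1}$$

Here $A$ is self-adjoint and negative with trace-class inverse, and $\mu=N(0,(-2A)^{-1})$. The function $U:H\to(-\infty,\infty]$ is convex and lower semicontinuous with $\mu(U<\infty)>0$. The drift $B$ is bounded and Borel. For $B=0$ the natural invariant measure is the log-concave measure $\nu\propto e^{-2U}\mu$.

### Previous results

*Finite dimension.* Strong well-posedness is due to Cépa [C] for Lipschitz $B$ and to Veretennikov [V] for $U=0$. Yang and Zhang [YZ] treat measurable drift with reflection in a smooth domain.

*Infinite dimension, $B=0$.* Zambotti [Z] proved that the finite-dimensional distributions of the Yosida approximations converge. He stressed that he did not prove that the limit solves (1.1). Ambrosio, Savaré and Zambotti [ASZ] constructed a Markov process for every log-concave measure and proved its stability in law. A gap in their closability proof was recently filled in [AGSS]. These results concern laws. Strong solutions were known under additional structure, such as pointwise constraints [NP, DZ] or reflection on a regular convex set [RZZ].

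*Infinite dimension, measurable $B$.* Da Prato, Flandoli, Priola and Röckner [DFPR] proved pathwise uniqueness for $U=0$ and **$\mu$-almost every** $x$, assuming that $(-A)^{-1+\delta}$ is of trace class. Da Prato, Flandoli, Röckner and Veretennikov [DFRV] allowed a convex $U$, again for almost every $x$. They require $\nabla U\in L^2(\mu)$ and conditions on $D^2U$, which excludes reflection. Results for every $x$ need more of $B$: Hölder continuity [DF, ABGS], rapid decay of its components [Wr], or a scalar pointwise structure [GP].

We remove all of these restrictions on $U$, $B$ and $x$ at once.

### The equation for a general measure

Let $\nu$ be a log-concave probability measure on $H$, and put $m(\nu)=(\int|z|^2d\nu)^{1/2}$, which is finite. We study the equation written formally as

$$dX_t=\big(\tfrac12\nabla\log\nu(X_t)+B(t,X_t)\big)\,dt+dW_t,\qquad X_0=x\in\operatorname{supp}\nu. \tag{1.2}$$

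A log-concave measure can be singular to all its translates [AGSS], so the first term need not have a pointwise meaning. We therefore define solutions by the mild Itô formula, as in Le Jan and Raimond [LR]. Theorem 3 compares this with the classical notions.

Let $\mathcal T$ be the space of bounded functions on $H$ with bounded Lipschitz gradient. Let $\mathcal G$ be the closure of $\{(\varphi,\nabla\varphi):\varphi\in\mathcal T\}$ in $L^2(\nu)\times L^2(\nu;H)$. If $(u,g)\in\mathcal G$ for some $g$, let $\nabla u$ be the $g$ of least norm. Then $\frac12\int|\nabla u|^2d\nu$ is a closed, densely defined form. We write $L$ for its generator and $P_t=e^{tL}$. For nondegenerate $\nu$ the field $g$ is unique by [AGSS], but we do not use this.

**Definition.** Let $\beta$ be a bounded progressive $H$-valued process. A *solution with drift $\beta$* from $x\in\operatorname{supp}\nu$ is a continuous adapted $H$-valued process $Y$ such that $Y_0=x$, $\operatorname{Law}(Y_t)\ll\nu$ for $t>0$, and

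$$f(Y_t)=P_{t-s}f(Y_s)+\int_s^t\big\langle\nabla P_{t-r}f(Y_r),\,dW_r+\beta_r\,dr\big\rangle \tag{1.3}$$

for all $0<s<t\le T$ and all bounded Lipschitz $f$. (We show below that $|\nabla P_rf|\le\operatorname{Lip}f$.) A *solution of (1.2)* is a solution $X$ with drift $\beta_t=B(t,X_t)$.

**Theorem 1 (well-posedness).** *Let $\nu$ be any log-concave probability measure on $H$, and let $B:[0,T]\times H\to H$ be Borel with $|B|\le b$. For every $x\in\operatorname{supp}\nu$, equation (1.2) has a pathwise unique solution, and it is adapted to the augmented filtration of $W$.*

*If $X,X'$ start from $x,x'$, and $\sigma$ is the first time that either has norm at least $a$, then*

$$\big\|1_{\{t<\sigma\}}(X_t-X'_t)\big\|_2\le C|x-x'|,\qquad t\le T,$$

*where $C$ depends only on $T$, $b$, $a$ and an upper bound for $m(\nu)$.*

Here $\|\cdot\|_2$ is the $L^2(\mathbb P)$ norm, and $\inf\emptyset=\infty$. We write $\|\cdot\|_\nu$ for the $L^2(\nu)$ norm.

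Suppose $\nu_n\to\nu$ weakly. For real or $H$-valued functions, write $g_n\rightsquigarrow g$ if for each $\varepsilon>0$ there is a bounded Lipschitz $\psi$ with

$$\|g-\psi\|_\nu<\varepsilon,\qquad\limsup_n\|g_n-\psi\|_{\nu_n}<\varepsilon.$$

A constant sequence $g_n=g$ has this property if $g$ is bounded and continuous. It also has it if $g$ is bounded and Borel and $\nu_n\to\nu$ in total variation.

**Theorem 2 (strong stability).** *Let $\nu_n\to\nu$ weakly, all log-concave, and let $x_n\in\operatorname{supp}\nu_n$ converge to $x\in\operatorname{supp}\nu$. Suppose that $|B_n|,|B|\le b$ and that $B_n(t,\cdot)\rightsquigarrow B(t,\cdot)$ for almost every $t$. Then the solutions driven by the same $W$ satisfy*

$$\sup_{t\le T}|X^n_t-X_t|\to0\quad\text{in probability}.$$

Let $U_n(z)=\inf_y\{U(y)+n|z-y|^2\}$ be the Yosida approximations. Define the boundary of $\{U<\infty\}$ in direction $h$ by

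$$F_h=\{z:\ U(z)<\infty,\ \ U(z+\varepsilon h)=\infty\text{ for all }\varepsilon>0\}.$$

**Theorem 3 (identification).** *In (a)–(c), let $A,U$ be as in (1.1) and $\nu\propto e^{-2U}\mu$.*

*(a) If $\nabla U$ is Lipschitz, the solutions of (1.2) are exactly the continuous mild solutions of (1.1).*

*(b) For general $U$, the mild solutions with $U_n$ in place of $U$ converge uniformly in probability to the solution $X$ of (1.2). Any continuous mild solution of (1.1) with a selection $g_t\in\partial U(X_t)$ satisfying $\int_0^T|g_t|^2dt<\infty$ a.s. coincides with this solution.*

*(c) For each $h\in D(A)$, almost surely, for all $0<s<t\le T$,*

$$\begin{aligned}\langle X_t-X_s,h\rangle={}&\int_s^t\big(\langle X_r,Ah\rangle-\partial_hU(X_r)+\langle B(r,X_r),h\rangle\big)dr\\&+\langle W_t-W_s,h\rangle-\ell^{h}(s,t]+\ell^{-h}(s,t].\end{aligned}$$

*Here $\ell^{\pm h}$ are atomless, locally finite, positive random measures on $(0,T]$, carried by $\{r:X_r\in F_{\pm h}\}$.*

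*(d) If $H=\mathbb R^d$ and $\nu=e^{-2V}dx$ with $V$ convex and lower semicontinuous, the solutions of (1.2) are exactly the solutions of $dX\in(-\partial V(X)+B)dt+dW$ in Cépa's sense.*

Part (c) shows that Zambotti's limit solves the inclusion, with reflection terms. For general $U$, uniqueness is asserted for (1.3), and not for the decomposition in (c) taken alone.

Two consequences involve only classical notions of solution.

**Corollary.** *Let $B$ be bounded and Borel.*

1. *The equation $dX=(AX+B(t,X))dt+dW$ has a pathwise unique, probabilistically strong mild solution for **every** $x\in H$.*
2. *The equation $dX=B(t,X)dt+dW$, normally reflected in an **arbitrary** convex body of $\mathbb R^d$, has a pathwise unique strong solution from every point of the body.*

## 2. Regular measures

Call $\nu$ *regular* if $\nu=e^{-2V}dx$ on a finite-dimensional subspace $E\subset H$, where $V$ is smooth and uniformly convex with bounded derivatives of every order $\ge2$. In this case we work with the classical generator $L=\frac12\Delta-\nabla V\cdot\nabla$ and its semigroup. Lemma 8, applied to a constant sequence, shows that they agree with those of Section 1.

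Every log-concave $\nu$ is a weak limit of regular measures. Let $\pi_N$ be the projection onto the first $N$ vectors of an orthonormal basis. Project $\nu$ by $\pi_N$, convolve with $N(0,\varepsilon I_N)$, multiply by $e^{-\varepsilon|x|^2}$ and normalize. The higher derivatives of the resulting potential are bounded because they are given by cumulants of uniformly log-concave conditional laws. A point $x$ is approximated by $\pi_Nx$.

By Borell's lemma [B], a weakly convergent sequence $\nu_n\to\nu$ of log-concave measures has a uniformly bounded exponential moment. Skorokhod's theorem therefore provides

$$Z_n\sim\nu_n,\qquad Z\sim\nu,\qquad Z_n\to Z\ \text{ a.s. and in }L^2. \tag{2.1}$$

The relation $g_n\rightsquigarrow g$ is then equivalent to $g_n(Z_n)\to g(Z)$ in $L^2$.

For regular $\nu$, let $\Gamma^\nu(x,\beta)$ be the solution of

$$dY=-\nabla V(Y)\,dt+\pi_E(\beta\,dt+dW),\qquad Y_0=x,$$

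where $\pi_E$ is the orthogonal projection onto $E$. Convexity gives

$$|\Gamma^\nu_t(x,\beta)-\Gamma^\nu_t(x',\beta')|\le|x-x'|+\int_0^t|\beta_r-\beta'_r|\,dr. \tag{2.2}$$

Thus, for bounded $1$-Lipschitz $f$, we have $|\nabla P_tf|\le1$. The spectral theorem gives $\|LP_tf\|_\nu\le t^{-1/2}$.

We use three more standard facts; see [BGL, BoGL]. For matrices and tensors, $\|\cdot\|$ is the Hilbert–Schmidt norm.

First, for any initial law $\lambda$,

$$\operatorname{Ent}(\lambda P_t\,|\,\nu)\le\frac{D^2}{2t},\qquad D^2=\iint|y-z|^2\lambda(dy)\nu(dz). \tag{2.3}$$

Second, let $\lambda=p_0\nu$, where $p_0$ is a positive constant plus a nonnegative function in $C_c^\infty(E)$. Call such a density *admissible*. Then $p_r=P_rp_0$ is bounded below and has bounded derivatives. Put

$$\mathcal I(r)=\int|\nabla\log p_r|^2p_r\,d\nu,\qquad\mathcal K(r)=\int\|\nabla^2\log p_r\|^2p_r\,d\nu.$$

The Bakry–Émery computation gives

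$$\frac d{dr}\operatorname{Ent}(p_r\nu\,|\,\nu)=-\frac12\mathcal I(r),\qquad\mathcal I'(r)\le-\mathcal K(r). \tag{2.4}$$

Third, for $\lambda=e^{-\Psi}dx$ let $\operatorname{div}_\lambda\phi=\operatorname{div}\phi-\langle\nabla\Psi,\phi\rangle$. Two integrations by parts give

$$\int(\operatorname{div}_\lambda\phi)^2d\lambda=\int\Big(\operatorname{tr}\big((D\phi)^2\big)+\langle\phi,\nabla^2\Psi\,\phi\rangle\Big)d\lambda. \tag{2.5}$$

We use this only for $\lambda=p_r\nu$ and for smooth bounded fields $\phi$ with bounded derivatives.

## 3. A dimension-free bound on the derivative of the flow

**Lemma 4.** *For admissible $p_0$ and $D$ as in (2.3),*

$$\int_0^\tau\mathcal K(r)^{1/4}dr\le8D^{1/2}\tau^{1/4}.$$

*Proof.* The function $\mathcal I$ is nonincreasing. By (2.3) and (2.4),

$$\tfrac r4\,\mathcal I(r)\le\operatorname{Ent}(p_{r/2}\nu\,|\,\nu)\le D^2/r.$$

Hence $\int_r^{2r}\mathcal K\le\mathcal I(r)\le4D^2/r^2$. Hölder's inequality gives $\int_r^{2r}\mathcal K^{1/4}\le\sqrt2\,D^{1/2}r^{1/4}$. Sum over $r=2^{-j}\tau$, $j\ge1$. ∎

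**Proposition 5.** *Let $\nu$ be regular. Let $B:[0,T]\times E\to E$ be smooth, with $|B|\le b$ and $B=0$ for $|x|\ge a$. Let $\Phi_{s,t}$ be the flow of*

$$dX=(-\nabla V(X)+B(t,X))\,dt+\pi_E\,dW,$$

*and let $J_{s,t}=D\Phi_{s,t}$. Choose $\tau>0$ such that*

$$21b^2\tau+24\,b\,(a+m(\nu))^{1/2}\tau^{1/4}\le\tfrac1{16}. \tag{3.1}$$

*Then, for all $x,v\in E$ and $0\le s\le t\le T$,*

$$\mathbb E|J_{s,t}(x)v|^2\le(5/4)^{\lceil T/\tau\rceil}|v|^2.$$

*Proof.* By the flow property and independence of increments, it suffices to prove the bound $\frac54|v|^2$ when $t-s\le\tau$. Fix $t$. Write $\Lambda=\nabla^2V\ge0$ and $G=DB$, so that $\partial_rJ_{s,r}=(G-\Lambda)J_{s,r}$ along the flow. Define the symmetric matrix

$$R(s,x)=\mathbb E\int_s^tJ_{s,r}(x)^{\top}\,(G+G^\top)(r,\Phi_{s,r}(x))\,J_{s,r}(x)\,dr.$$

Since $\Lambda\ge0$,

$$\mathbb E\big[J_{s,t}(x)^\top J_{s,t}(x)\big]\le I+R(s,x).$$

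We shall prove $\|R(s,x)\|\le\frac14$ for $t-s\le\tau$.

The spatial derivatives of the flow have deterministic bounds. Thus $R$ and its spatial derivatives are bounded, which justifies the computations below. The backward Kolmogorov equation for the Markov process $(\Phi,Jv)$ reads

$$(\partial_s+L+B\cdot\nabla)R-\Lambda R-R\Lambda+G^\top(I+R)+(I+R)G=0,\qquad R(t,\cdot)=0. \tag{3.2}$$

*Step 1: reduction to a ball.* Let

$$\rho(s)=\sup\{\|R(r,x)\|:\ s\le r\le t,\ x\in E\}.$$

For $|x|>a$, let $\zeta$ be the minimum of $t$ and the first time that $\Phi_{s,\cdot}(x)$ enters the closed ball of radius $a$. Up to time $\zeta$ we have $G=0$, so $J_{s,\zeta}$ is a contraction. By the strong Markov property,

$$R(s,x)=\mathbb E\big[J_{s,\zeta}^\top R(\zeta,\Phi_{s,\zeta})J_{s,\zeta}\big].$$

The supremum defining $\rho$ may therefore be restricted to the compact ball $|x|\le a$. In particular $\rho$ is continuous, and $\rho(t)=0$. It is enough to show that

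$$t-s\le\tau\ \text{ and }\ \rho(s)\le\tfrac12\quad\Longrightarrow\quad\|R(s,x)\|\le\tfrac14\ \text{ for }|x|\le a. \tag{3.3}$$

Indeed, applying (3.3) at all times in $[s,t]$ improves $\rho(s)\le\frac12$ to $\rho(s)\le\frac14$, and continuity concludes.

*Step 2: an energy identity.* Assume the hypotheses of (3.3). Take an admissible $p_0$ and put $\lambda_r=p_{r-s}\nu$ for $s\le r\le t$. Set

$$\Theta=R+R^2,\qquad\mathcal Q(r)=\int\big(\|\nabla R\|^2+4\operatorname{tr}(R\Lambda R)\big)d\lambda_r.$$

Since $(\partial_r+L)\|R\|^2=2\langle R,(\partial_r+L)R\rangle+\|\nabla R\|^2$, equation (3.2) gives

$$-\frac d{dr}\int\|R\|^2d\lambda_r=-\mathcal Q+2\int\langle R,B\cdot\nabla R\rangle\,d\lambda_r+4\int\operatorname{tr}(\Theta G)\,d\lambda_r. \tag{3.4}$$

The middle term is at most $b\sqrt{\mathcal Q}$, because $\|R\|\le\frac12$.

*Step 3: removing the derivative of $B$.* In an orthonormal basis $(e_i)$ of $E$, we have $\operatorname{tr}(\Theta G)=\sum_i\langle\Theta e_i,\nabla B^i\rangle$. Integration by parts and Cauchy–Schwarz give

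$$\Big|\int\operatorname{tr}(\Theta G)\,d\lambda_r\Big|\le b\Big(\sum_i\int\big(\operatorname{div}_{\lambda_r}(\Theta e_i)\big)^2d\lambda_r\Big)^{1/2}.$$

Apply (2.5) with $\Psi=2V-\log p_{r-s}$. The sum on the right is at most

$$\int\Big(\|\nabla\Theta\|^2+2\operatorname{tr}(\Theta\Lambda\Theta)+\|\Theta\|^2\,\|\nabla^2\log p_{r-s}\|\Big)d\lambda_r.$$

From $\|R\|\le\frac12$ we obtain $\|\nabla\Theta\|\le2\|\nabla R\|$, $\|\Theta\|\le\frac34$, and

$$\operatorname{tr}(\Theta\Lambda\Theta)=\|\Lambda^{1/2}R(I+R)\|^2\le\tfrac94\operatorname{tr}(R\Lambda R).$$

The sum is thus at most $4\mathcal Q+\frac9{16}\mathcal K(r-s)^{1/2}$. Substituting into (3.4),

$$-\frac d{dr}\int\|R\|^2d\lambda_r\le-\mathcal Q+9b\sqrt{\mathcal Q}+3b\,\mathcal K(r-s)^{1/4}\le21b^2+3b\,\mathcal K(r-s)^{1/4}.$$

Integrate over $[s,t]$ and use Lemma 4:

$$\int\|R(s,\cdot)\|^2p_0\,d\nu\le21b^2\tau+24\,b\,D^{1/2}\tau^{1/4}.$$

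Finally let $p_0\nu\to\delta_x$ with convergence of second moments, where $|x|\le a$. The limit of $D$ is at most $a+m(\nu)$. So (3.1) gives $\|R(s,x)\|^2\le\frac1{16}$, which proves (3.3). ∎

## 4. The solution map of a log-concave measure

We now extend $\Gamma^\nu$ to every log-concave $\nu$.

### 4.1 Convergence of semigroups and their gradients

The energy inequality in the next lemma is closely related to the work of Klartag and Putterman [KP].

**Lemma 6.** *Let $\nu$ be regular, let $u\in C^1(E)$ be bounded with $|\nabla u|\le1$, and let $\delta>0$. There is $\varphi\in\mathcal T$, defined on all of $H$, such that*

$$|\nabla\varphi|\le1,\qquad\operatorname{Lip}(\nabla\varphi)\le\delta^{-1/2},\qquad\|\varphi-u\|_\nu\le\sqrt\delta,\qquad\|\nabla\varphi\|_\nu\le\|\nabla u\|_\nu.$$

*Proof.* Let $Z\sim\nu$, let $\xi$ be an independent standard Gaussian vector in $E$, and put $Y=Z+\sqrt\delta\,\xi$. The conditional law of $Z$ given $Y=y$ is $\nu_y\propto e^{-|z-y|^2/2\delta}\nu(dz)$. By the Brascamp–Lieb inequality its Poincaré constant is at most $\delta$.

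Put $\psi(y)=\int u\,d\nu_y$. Then $\nabla\psi(y)=\delta^{-1}\operatorname{Cov}_{\nu_y}(z,u)$. Applying the Poincaré inequality to $u$ and to linear functions gives

$$|\nabla\psi(y)|^2\le\int|\nabla u|^2d\nu_y.$$

Define $\varphi(x)=\mathbb E\,\psi(\pi_Ex+\sqrt\delta\,\xi)$. Jensen's inequality gives the first and fourth bounds. Gaussian integration by parts gives the second. Since $\varphi(Z)=\mathbb E[\psi(Y)|Z]$,

$$\|\varphi-u\|_\nu^2\le\mathbb E|\psi(Y)-u(Z)|^2=\mathbb E\operatorname{Var}_{\nu_Y}(u)\le\delta.\qquad∎$$

**Lemma 7.** *Let $Z\sim\nu$ and $Z'\sim\nu'$, with $\nu,\nu'$ regular and $\|Z-Z'\|_2\le\delta$, where $0<\delta\le1$. Let $f$ be bounded and $1$-Lipschitz. Put $u_t=P_tf$ and $u'_t=P'_tf$, and let $\varphi_t,\varphi'_t$ be given by Lemma 6. For $t>0$,*

$$\|u_t(Z)-u'_t(Z')\|_2+\|\nabla u_t(Z)-\nabla u'_t(Z')\|_2+\|\nabla u_t-\nabla\varphi_t\|_\nu\le C_t\,\delta^{1/8},$$

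*where $C_t$ depends only on $t$.*

*Proof.* We omit the index $t$. Integration by parts gives

$$\|\nabla u-\nabla\varphi'\|_\nu^2=\|\nabla\varphi'\|_\nu^2-\|\nabla u\|_\nu^2-4\int(u-\varphi')Lu\,d\nu.$$

The function $|\nabla\varphi'|^2$ is $2\delta^{-1/2}$-Lipschitz, so

$$\|\nabla\varphi'\|_\nu^2\le\|\nabla u'\|_{\nu'}^2+2\sqrt\delta.$$

Put $w_t=u_t(Z)-u'_t(Z')$. Then $\|(u-\varphi')(Z)-w\|_2\le2\sqrt\delta$, and $\dot w=Lu(Z)-L'u'(Z')$. Add the resulting inequality to the one obtained by exchanging $\nu$ and $\nu'$:

$$0\le\|\nabla u-\nabla\varphi'\|_\nu^2+\|\nabla u'-\nabla\varphi\|_{\nu'}^2\le4\sqrt\delta+16\sqrt{\delta/t}-4\,\mathbb E[w\dot w]. \tag{4.1}$$

Since $\|w_0\|_2\le\delta$, integration in time gives $\|w_t\|_2\le C_t\delta^{1/4}$. Also $\|\dot w_t\|_2\le2t^{-1/2}$. Hence the right side of (4.1) is at most $C_t\delta^{1/4}$.

Taking $Z'=Z$ bounds $\|\nabla u-\nabla\varphi\|_\nu$, and the same bound holds for $\nu'$. Finally,

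$$\|\nabla u(Z)-\nabla u'(Z')\|_2\le\|\nabla u-\nabla\varphi'\|_\nu+\sqrt\delta+\|\nabla\varphi'-\nabla u'\|_{\nu'}.\qquad∎$$

**Lemma 8.** *Let regular measures $\nu_n$ converge weakly to $\nu$. For bounded Lipschitz $f$ and $t>0$,*

$$P^n_tf\rightsquigarrow P_tf,\qquad\nabla P^n_tf\rightsquigarrow\nabla P_tf.$$

*In particular $|\nabla P_tf|\le\operatorname{Lip}f$.*

*Proof.* Assume $\operatorname{Lip}f\le1$ and use (2.1). By Lemma 7, $P^n_tf(Z_n)$ and $\nabla P^n_tf(Z_n)$ converge in $L^2$.

Let $\varphi_n$ be given by Lemma 6 for $P^n_tf$, with $\delta_n=\|Z_n-Z\|_2+1/n$. By Lemmas 6 and 7, $\varphi_n(Z)$ and $\nabla\varphi_n(Z)$ have the same two limits. The limits therefore have the form $u_t(Z)$ and $g_t(Z)$, with $(u_t,g_t)\in\mathcal G$.

For $\psi\in\mathcal T$, passing to the limit from $\nu_n$ gives

$$\Big|\int\langle g_t,\nabla\psi\rangle\,d\nu\Big|\le2t^{-1/2}\|\psi\|_\nu,\qquad\int(u_t-f)\psi\,d\nu=-\frac12\int_0^t\!\!\int\langle g_s,\nabla\psi\rangle\,d\nu\,ds.$$

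Both relations extend from the pairs $(\psi,\nabla\psi)$ to all of $\mathcal G$.

By the first relation, $g_t$ is orthogonal to every $g$ with $(0,g)\in\mathcal G$. Hence $g_t=\nabla u_t$. It also shows that $u_t\in D(L)$ with $\|Lu_t\|_\nu\le t^{-1/2}$. The second relation now reads $u_t=f+\int_0^tLu_s\,ds$. Thus $u_t=P_tf$. ∎

### 4.2 Strong convergence of the processes

We use the chaos expansion of a diffusion, which goes back to [VK]. Malliavin bounds were used to construct strong solutions in [MP].

Let $\Pi_k$ be the projection onto the $k$-th Wiener chaos of $W$. For square-integrable progressive $\phi$,

$$\Pi_{k+1}\int\langle\phi_r,dW_r\rangle=\int\langle\Pi_k\phi_r,dW_r\rangle. \tag{4.2}$$

This follows by testing against iterated integrals with the Itô isometry. It remains valid when the filtration is larger than that of $W$.

**Proposition 9.** *The map $\Gamma$ has a unique extension to all log-concave $\nu$ and all $x\in\operatorname{supp}\nu$ with the following property. If $\nu_n\to\nu$ weakly and $\operatorname{supp}\nu_n\ni x_n\to x\in\operatorname{supp}\nu$, then*

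$$\sup_{t\le T}|\Gamma^{\nu_n}_t(x_n,\beta)-\Gamma^\nu_t(x,\beta)|\to0\quad\text{in probability}$$

*for every bounded progressive $\beta$. The extension satisfies (2.2).*

*Proof.* It suffices to show that the processes are Cauchy when the $\nu_n$ are regular. Interlacing two sequences then shows that the limit is well defined. A diagonal argument gives convergence for general $\nu_n$, and (2.2) passes to the limit.

By Girsanov's theorem, $W+\int\beta\,dt$ is a Wiener process under an equivalent measure. We may therefore assume $\beta=0$.

On a product extension of the probability space, take variables (2.1) independent of $W$. Let $X^n=\Gamma^{\nu_n}(Z_n,0)$, which is stationary and reversible. The projections $\Pi_k$ act with the variables (2.1) held fixed.

*Step 1: each chaos converges.* We claim that $\Pi_k\,g_n(X^n_t)$ converges in $L^2$ whenever $g_n\rightsquigarrow g$, for real or $H$-valued functions. We use induction on $k$.

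By stationarity,

$$\|\Pi_k(g_n-\psi)(X^n_t)\|_2\le\|g_n-\psi\|_{\nu_n}.$$

The approximants $\psi$ can be chosen with finite-dimensional range. So for each $k$ it suffices to treat $g_n=f$, with $f$ real, bounded and $1$-Lipschitz. Itô's formula gives

$$f(X^n_t)=P^n_tf(Z_n)+\int_0^t\langle\nabla P^n_{t-r}f(X^n_r),dW_r\rangle.$$

The case $k=0$ is Lemma 8. By (4.2),

$$\Pi_{k+1}f(X^n_t)=\int_0^t\big\langle\Pi_k[\nabla P^n_{t-r}f(X^n_r)],dW_r\big\rangle.$$

For each $r<t$, the integrand converges in $L^2$ by Lemma 8 and the induction hypothesis. Its $L^2$ norm is at most $1$. Dominated convergence proves the claim.

*Step 2: no mass escapes to high chaoses.* By (2.2), $f(X^n_t)$ is $\sqrt t$-Lipschitz along Cameron–Martin shifts of $W$. Its Malliavin derivative thus has norm at most $\sqrt t$, and

$$\sum_kk\,\|\Pi_kf(X^n_t)\|_2^2\le t.$$

With Step 1, this shows that $f(X^n_t)$ converges in $L^2$. Taking truncated coordinates for $f$, we see that $\pi_NX^n_t$ converges in probability for all $N$ and $t$.

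*Step 3: uniformity in time.* As in [Z, Lemma 4.1], we use the Lyons–Zheng decomposition. For smooth $1$-Lipschitz $f$, the increment $f(X^n_t)-f(X^n_s)$ is half the difference of a forward and a backward martingale increment. Each has bracket at most $|t-s|$. Hence

$$\mathbb E|f(X^n_t)-f(X^n_s)|^4\le C|t-s|^2$$

with a universal $C$. By approximation this holds for all $1$-Lipschitz $f$. By Kolmogorov's criterion, the processes $f(X^n)$ are equicontinuous in probability, uniformly in $f$ and $n$.

Applied to coordinates, this makes $\pi_NX^n$ uniformly Cauchy in probability. Now apply it to $f(z)=|z-\pi_Nz|$. Since $\sup_n\|Z_n-\pi_NZ_n\|_2\to0$, we get $\sup_t|X^n_t-\pi_NX^n_t|\to0$ in probability as $N\to\infty$, uniformly in $n$. Thus $X^n$ is Cauchy in probability in $C([0,T];H)$.

*Step 4: deterministic starting points.* Let

$$d_{nj}=\sup_t|\Gamma^{\nu_n}_t(x_n,0)-\Gamma^{\nu_j}_t(x_j,0)|.$$

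It is independent of the event $S_{nj}=\{|Z_n-x_n|<\varepsilon,\ |Z_j-x_j|<\varepsilon\}$. By (2.2),

$$\mathbb P(S_{nj})\,\mathbb P(d_{nj}>3\varepsilon)\le\mathbb P\big(\sup_t|X^n_t-X^j_t|>\varepsilon\big)\to0.$$

Since $x\in\operatorname{supp}\nu$, we have $\liminf_{n,j}\mathbb P(S_{nj})\ge\mathbb P(|Z-x|<\varepsilon)>0$. Hence $d_{nj}\to0$ in probability. ∎

By construction, $\Gamma^\nu(x,\beta)$ is adapted to the augmented filtration generated by $W$ and $\beta$. It equals $\Gamma^\nu(x,0)$ driven by $W+\int\beta\,dt$. Also, by Lemma 8 and (2.1),

$$P_tf(y)=\mathbb Ef(\Gamma^\nu_t(y,0))\quad\text{for }\nu\text{-a.e. }y. \tag{4.3}$$

The right side is jointly continuous on $[0,T]\times\operatorname{supp}\nu$.

**Lemma 10.** *Let $t>0$. The law of $Y=\Gamma^\nu_t(x,\beta)$ is absolutely continuous with respect to $\nu$.*

*Moreover, let $(\nu_n,x_n)\to(\nu,x)$ as in Proposition 9, and let the $\beta^n$ be uniformly bounded. Suppose that $Y_n=\Gamma^{\nu_n}_t(x_n,\beta^n)\to Y$ in probability. If $g_n\rightsquigarrow g$, then $g_n(Y_n)\to g(Y)$ in probability.*

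*Proof.* Relative entropy is jointly lower semicontinuous. So (2.3) bounds the entropy of the law of $\Gamma^\nu_t(x,0)$ by $(|x|+m(\nu))^2/2t$, for every log-concave $\nu$. The entropy inequality, Girsanov's theorem and Cauchy–Schwarz give, for $|\beta|\le b$ and Borel $S$,

$$\mathbb P\big(\Gamma^\nu_t(x,\beta)\in S\big)^2\le e^{b^2T}\,\frac{\log2+(|x|+m(\nu))^2/2t}{\log(1/\nu(S))}. \tag{4.4}$$

This proves absolute continuity.

Choose $\psi$ as in the definition of $\rightsquigarrow$, with error $\varepsilon^2$. Then $\nu_n(|g_n-\psi|>\varepsilon)\le\varepsilon^2$ for large $n$, and likewise for $\nu$ and $g$. By (4.4), the probabilities of $|g_n-\psi|(Y_n)>\varepsilon$ and of $|g-\psi|(Y)>\varepsilon$ are at most $C|\log\varepsilon|^{-1/2}$ for large $n$. Since $\psi(Y_n)\to\psi(Y)$ in probability, the result follows. ∎

**Proposition 11.** *The process $\Gamma^\nu(x,\beta)$ is the unique solution with drift $\beta$ from $x$.*

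*Proof.* For regular measures, (1.3) is Itô's formula. It passes to the limit by Lemmas 8 and 10 and bounded convergence. So $\Gamma^\nu(x,\beta)$ is a solution.

For uniqueness we may assume $\beta=0$, by Girsanov's theorem. Let $Y$ be any solution, and let $Y'=\Gamma^\nu(x,0)$. Use the continuous version (4.3) and let $s\downarrow0$ in (1.3):

$$f(Y_t)=P_tf(x)+\int_0^t\langle\nabla P_{t-r}f(Y_r),dW_r\rangle. \tag{4.5}$$

The same identity holds for $Y'$. In particular $Y_t$ and $Y'_t$ have the same law.

We claim that $\Pi_kg(Y_t)=\Pi_kg(Y'_t)$ for all $k$, $t$ and bounded Borel $g$. This is clear for $k=0$. If it holds for $k$, then (4.2) and (4.5) give it for $k+1$ and bounded Lipschitz $g$. Such functions are dense in $L^2$ of the common law, so the claim follows.

Summing over $k$ gives $\mathbb E[g(Y_t)\,|\,W]=g(Y'_t)$, because $Y'$ is a function of $W$. The variables $g(Y_t)$ and $g(Y'_t)$ have the same $L^2$ norm, so they are equal. Hence $Y_t=Y'_t$ a.s. for each $t$, and $Y=Y'$ by continuity. ∎

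Thus $X$ solves (1.2) if and only if

$$X=\Gamma^\nu\big(x,B(\cdot,X)\big). \tag{4.6}$$

## 5. Proofs of Theorems 1 and 2

Both theorems rest on one inequality. For $Y=\Gamma^\nu(y,\beta)$, a drift $B$ and a stopping time $\sigma$, define the defect

$$\mathcal D(Y)=\int_0^T\big\|1_{\{s<\sigma\}}\big(\beta_s-B(s,Y_s)\big)\big\|_2\,ds.$$

**Proposition 12.** *Let $\nu$ be log-concave with $m(\nu)\le m$, and let $B$ be Borel with $|B|\le b$. Let $Y=\Gamma^\nu(y,\beta)$ and $Y'=\Gamma^\nu(y',\beta')$ satisfy $|Y_s|,|Y'_s|\le a$ for $s<\sigma$. Then, for $t\le T$,*

$$\big\|1_{\{t<\sigma\}}(Y_t-Y'_t)\big\|_2\le C(T,b,a,m)\,\big(|y-y'|+\mathcal D(Y)+\mathcal D(Y')\big).$$

*Proof.* First let $\nu$ be regular and $B:[0,T]\times E\to E$ smooth. Multiplying by a cutoff, we may assume that $B=0$ for $|x|\ge a+1$, without changing the defects.

Subtracting the noise turns the equations into ordinary differential equations. The Alekseev–Gröbner formula therefore holds pathwise:

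$$Y_t-\Phi_{0,t}(y)=\int_0^tJ_{s,t}(Y_s)\big(\pi_E\beta_s-B(s,Y_s)\big)\,ds.$$

The random field $J_{s,t}(\cdot)$ is independent of $\mathcal F_s$, and $1_{\{t<\sigma\}}\le1_{\{s<\sigma\}}$. Proposition 5 and Minkowski's inequality give

$$\|1_{\{t<\sigma\}}(Y_t-\Phi_{0,t}(y))\|_2\le C\,\mathcal D(Y).$$

The same holds for $Y'$. Integrating $J_{0,t}$ along a segment gives $\|\Phi_{0,t}(y)-\Phi_{0,t}(y')\|_2\le C|y-y'|$. This proves the inequality in the first case. It extends to continuous $B:[0,T]\times H\to H$ by approximating $\pi_EB$ locally uniformly on $[0,T]\times E$.

Next let $\nu$ be general and $B$ continuous. Take regular approximations $Y^n,Y'^n$ from Proposition 9. Let $\sigma_n$ be the minimum of $\sigma$ and the first time that either approximation has norm at least $a+1$. For each $s$, $1_{\{s<\sigma_n\}}\to1_{\{s<\sigma\}}$ in probability. Apply the previous case with $a+1$ and $m+1$, and use bounded convergence.

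Finally let $B$ be Borel. Approximate it by Lipschitz functions bounded by $b$, in $L^2$ of the finite measure $ds\,(\operatorname{Law}Y_s+\operatorname{Law}Y'_s)$. The defects converge and the constant is unchanged. ∎

**Proof of Theorem 1.** By (4.6), solutions have zero defect. Proposition 12 gives the Lipschitz estimate. Taking $x=x'$ and letting $a\to\infty$ gives pathwise uniqueness.

For existence, let $X=\Gamma^\nu(x,0)$ be driven by a Wiener process $\widetilde W$. Under an equivalent measure, $W=\widetilde W-\int B(s,X_s)ds$ is a Wiener process, and $(X,W)$ satisfies (4.6). We show that $X$ is adapted to $W$.

Choose Lipschitz drifts $B^k$, bounded by $b$, that converge to $B$ in $L^2(ds\operatorname{Law}X_s)$. By (2.2), Picard iteration gives a solution $X^k=\Gamma^\nu(x,B^k(\cdot,X^k))$ driven by $W$ and adapted to $W$.

Let $\sigma$ be the first time that $\Gamma^\nu(x,0)$, driven by $W$, has norm at least $a-bT$. Before $\sigma$, both $X$ and $X^k$ have norm at most $a$. Proposition 12, with drift $B^k$, gives

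$$\|1_{\{t<\sigma\}}(X^k_t-X_t)\|_2\le C\int_0^T\|(B-B^k)(s,X_s)\|_2\,ds\to0.$$

Since $\mathbb P(\sigma\le T)\to0$ as $a\to\infty$, we get $X^k_t\to X_t$ in probability. So $X$ is an adapted functional of $W$. Relation (4.6) depends only on the joint law of $(X,W)$. The same functional therefore gives a solution on any probability space. ∎

**Proof of Theorem 2.** Put $\beta=B(\cdot,X)$ and $Y^n=\Gamma^{\nu_n}(x_n,\beta)$. By Proposition 9, $Y^n\to X$ uniformly in probability. By Lemma 10,

$$\int_0^T\|\beta_s-B_n(s,Y^n_s)\|_2\,ds\to0.$$

We have $|X^n-Y^n|\le2bT$ and $\sup_nm(\nu_n)<\infty$. Apply Proposition 12 with drift $B_n$, stopping when $|Y^n|$ reaches $a-2bT$. Letting $n\to\infty$ and then $a\to\infty$ gives $X^n_t\to X_t$ in probability for every $t$.

Lemma 10 now gives $B_n(s,X^n_s)\to\beta_s$ in probability for almost every $s$. By (2.2),

$$\sup_t|X^n_t-Y^n_t|\le\int_0^T|B_n(s,X^n_s)-\beta_s|\,ds\to0\quad\text{in probability}.\qquad∎$$

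## 6. Proof of Theorem 3

**(a)** Let $E_N$ be the span of the first $N$ eigenvectors of $A$. Let $U^N$ be a mollification of $U|_{E_N}$ at scale $1/N$. The potentials $-\frac12\langle Az,z\rangle+U^N(z)$ define regular measures on $E_N$. These converge weakly to $\nu$ by dominated convergence, since $U$ has an affine minorant.

The corresponding processes are Galerkin approximations of

$$dY=(AY-\nabla U(Y)+\beta)\,dt+dW,$$

with an additional drift error $O(1/N)$. By Gronwall's lemma they converge in $L^2$, at each time, to its mild solution. So $\Gamma^\nu(x,\beta)$ is that mild solution, and (4.6) proves (a). Here $\operatorname{supp}\nu=H$.

**(b)** The functions $U_n$ have Lipschitz gradients and increase to $U$. Hence $\nu_n\propto e^{-2U_n}\mu$ converges to $\nu$ in total variation. The first claim follows from (a) and Theorem 2.

For the second, let $Y$ be a mild solution with selection $g$. Put $\beta=B(\cdot,Y)$, $Y^n=\Gamma^{\nu_n}(x,\beta)$ and $g^n=\nabla U_n(Y^n)$. Then $g^n\in\partial U(Y^n-g^n/2n)$. Monotonicity gives

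$$\frac12\frac d{dt}|Y^n-Y|^2\le-\frac1{2n}\langle g^n-g,g^n\rangle\le\frac{|g|^2}{8n}.$$

Thus $Y=\lim Y^n=\Gamma^\nu(x,\beta)$, which is (4.6).

**(d)** Let $V_n$ be the Yosida approximations of $V$, and $\nu_n\propto e^{-2V_n}dx$. Mollifying $V_n$ and adding $\varepsilon|z|^2$ shows, as in (a), that $\Gamma^{\nu_n}(x,\beta)$ solves the classical equation with potential $V_n$.

Cépa's theorem [C] says that the inclusion driven by a Brownian motion has a unique solution, which is the limit of its Yosida approximations. By Girsanov's theorem it applies to the driver $W+\int\beta\,dt$. Since $\nu_n\to\nu$, that solution is $\Gamma^\nu(x,\beta)$. Now use (4.6).

**(c)** By Girsanov's theorem we may assume $B=0$. By (2.2), $\Gamma^\nu(\cdot,0)$ has a version that is $1$-Lipschitz in the starting point. By Proposition 9, the invariance of $\nu$ and the flow property pass to the limit from regular measures.

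It therefore suffices to prove the decomposition on $[0,T]$ for the stationary process. It then holds from $\nu$-almost every point. Since $\operatorname{Law}(X_s)\ll\nu$, it holds after each time $s>0$ from every point of the support.

*Step 1: one-dimensional sections.* We use the decomposition from [Z, Proposition 3.1]. Normalize $h\neq0$ so that $\langle-2Ah,h\rangle=1$. Write $z=y+\theta h$, with $\theta=\langle z,-2Ah\rangle$. Then $\mu=\mu^\perp(dy)\otimes N(0,1)(d\theta)$. For fixed $y$,

$$q_n(\theta)=e^{-2U_n(y+\theta h)-\theta^2/2}\ \downarrow\ q(\theta)=e^{-2U(y+\theta h)-\theta^2/2}.$$

These functions are log-concave and upper semicontinuous. Let $q'$ be the almost everywhere derivative of $q$. By unimodality,

$$\int|q_n'|\,d\theta+\int|q'|\,d\theta\le4\max q_1\le Ce^{C|y|}, \tag{6.1}$$

and the right side is $\mu^\perp$-integrable.

Let $\theta_+=\sup\{q>0\}$. Terms containing $q(\theta_+)$ are read as zero when $\theta_+$ is not finite. The mass of $(q_n')^-d\theta$ on $[\theta,\infty)$ is $\sup_{[\theta,\infty)}q_n$, which decreases to $\sup_{[\theta,\infty)}q$. Consequently,

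$$(q_n')^-d\theta\to(q')^-d\theta+q(\theta_+)\delta_{\theta_+}\quad\text{weakly}.$$

On a compact interval in the interior of $\{q>0\}$, convexity gives $q_n'\to q'$ in $L^1$. Outside it, use $(q_n'-q')^-\le(q_n')^-+|q'|$. Exhausting the interior, we obtain for bounded continuous $\psi\ge0$ on $H$

$$\limsup_n\int\psi(y+\theta h)\,(q_n'-q')^-\,d\theta\le\psi(y+\theta_+h)\,q(\theta_+). \tag{6.2}$$

*Step 2: splitting the drift.* Write

$$\langle z,Ah\rangle-\partial_hU_n(z)=\frac{q_n'}{2q_n}=c_n+k_n,\qquad c_n=\frac{q'}{2q_n},\qquad k_n=\frac{q_n'-q'}{2q_n}.$$

Put $c=q'/2q=\langle z,Ah\rangle-\partial_hU(z)$, which is defined $\nu$-almost everywhere.

By (6.1), $c\in L^1(\nu)$ and $\sup_n\int|k_n|\,d\nu_n<\infty$. Dominated convergence gives, for bounded continuous $\psi$,

$$\int|c_n-\psi|\,d\nu_n\to\int|c-\psi|\,d\nu. \tag{6.3}$$

By (6.1), (6.2) and the reverse Fatou lemma, for bounded continuous $\psi\ge0$,

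$$\limsup_n\int\psi\,k_n^-\,d\nu_n\le\int\psi\,d\varrho. \tag{6.4}$$

Here $\varrho$ is a constant multiple of $\int q(\theta_+)\,\delta_{y+\theta_+h}\,\mu^\perp(dy)$. It is a finite measure carried by $F_h$.

*Step 3: passage to the limit.* Use (2.1), and let $X^n=\Gamma^{\nu_n}(Z_n,0)$ and $X=\Gamma^\nu(Z,0)$. Then $X^n\to X$ uniformly in probability. By (a), stationarity and (6.3), the processes $N^n_t=\int_0^tk_n(X^n_r)\,dr$ converge uniformly in probability to

$$N_t=\langle X_t-X_0,h\rangle-\langle W_t,h\rangle-\int_0^tc(X_r)\,dr.$$

Pass to an almost surely convergent subsequence. The total variations $|N^n|_{\rm var}$ are bounded in $L^1$. By Fatou's lemma, the continuous process $N$ has finite variation.

Along any subsequence with bounded variations, every weak limit of $(dN^n)^-$ dominates $(dN)^-$. Hence, for $\varepsilon>0$ and bounded continuous $\psi\ge0$,

$$\int_0^T\psi(X)\,(dN)^-\le\liminf_n\Big(\int_0^T\psi(X^n_r)\,k_n^-(X^n_r)\,dr+\varepsilon|N^n|_{\rm var}\Big).$$

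Take expectations, use (6.4), and let $\varepsilon\to0$:

$$\mathbb E\int_0^T\psi(X)\,(dN)^-\le T\int\psi\,d\varrho.$$

This inequality between finite measures extends to Borel $\psi\ge0$. So $\ell^h=(dN)^-$ is carried by $\{r:X_r\in F_h\}$. Replacing $h$ by $-h$ gives the same conclusion for $\ell^{-h}=(dN)^+$ and $F_{-h}$. This proves (c). ∎

The Corollary follows from Theorem 1, using Theorem 3(a) with $U=0$ and Theorem 3(d) with $\nu$ uniform on the convex body.
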